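# Roth's theorem and the Subspace Theorem in positive characteristic, with applications to automatic continued fractions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theorems of Roth and Schmidt fail over function fields of characteristic $p$. We prove that they hold, effectively, once the exceptions are allowed to move in families $\sum a_jb_j^{\,p^e}$ of bounded complexity. We deduce that the approximation exponent of every algebraic Laurent series is rational. We also deduce that a $k$-automatic continued fraction is quadratic or transcendental unless $k$ is a power of $p$. A separate short argument proves the conjecture of Han and Hu on the Thue–Morse and period-doubling continued fractions.

## 1. Introduction

Throughout, $F$ is a perfect field of characteristic $p$, and $q$ denotes a power of $p$. Put $K=F(T)$ and $K_\infty=F((1/T))$, with $\log|f|=\deg f$. For irrational $\alpha\in K_\infty$, let $P_i/Q_i$ be the convergents and $d_i=\deg Q_i$. Then $\log|\alpha-P_i/Q_i|=-d_i-d_{i+1}$, and the approximation exponent of $\alpha$ is
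$$\mu(\alpha)=1+\limsup d_{i+1}/d_i .$$

### 1.1. Previous results

Mahler [M2] observed that Roth's theorem fails in $K_\infty$. The series $\alpha=\sum T^{-p^i}$ is approximated with exponent $p$ by the rational functions $\alpha-\alpha^q$.

The failure is understood for *hyperquadratic* $\alpha$, those which are a Möbius transform of some $\alpha^q$. For these, de Mathan [dM] proved that $\mu(\alpha)$ is rational. Schmidt [S] and Thakur [T] showed that every rational value $\ge2$ occurs. For other algebraic $\alpha$, the general results are upper bounds: the Thue-type bounds of Osgood [Os] and Lasjaunias–de Mathan [LM], and the bounds of Kim–Thakur–Voloch [KTV] under deformation-theoretic hypotheses. Whether $\mu(\alpha)$ can be irrational is asked in [KTV] and recorded as open in [Oo].

Bugeaud [B] used the Subspace Theorem to show that a real automatic continued fraction is quadratic or transcendental. Han and Hu [HH] studied the analogous question for power series. They proved that the Thue–Morse and period-doubling Stieltjes fractions are 2-automatic modulo 4, and conjectured the same modulo every $2^m$. The corresponding regular continued fractions are algebraic of degree 4 in characteristic 2 [BH, HL]. Hu and Kalinin [HK] recently proved that algebraicity forces $p$-automaticity when the letters are *algebraically independent indeterminates*. Their proof varies the letters independently, so it does not apply to partial quotients in $F[T]$.

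### 1.2. New results

**Theorem 1 (Roth's theorem in characteristic $p$).** *Let $\alpha\in K_\infty$ be algebraic and irrational, and let $\varepsilon>0$. There is a finite-dimensional $F$-space $E$ of algebraic functions, with basis $b_1,\dots,b_R$, such that all but finitely many reduced fractions with $|\alpha-P/Q|\le|Q|^{-2-\varepsilon}$ have the form*
$$\frac PQ=\frac{\sum_j a_jb_j^{\,q}}{\sum_j a'_jb_j^{\,q}},\qquad a_j,a_j'\in E,\quad q\asymp\deg Q .$$
*Moreover, there is a finite set of pairs $(\rho,\rho')$ of positive rationals such that, whenever $d_{i+1}\ge(1+\varepsilon)d_i$, one of these pairs and some $q$ satisfy*
$$d_i=\rho q+O(\sqrt q),\qquad d_{i+1}=\rho' q+O(\sqrt q).$$

If $F$ is finite, so is $E$. The exceptions to Roth's inequality then lie in finitely many sequences indexed by $q$, like Mahler's $\alpha-\alpha^q$.

For an $a\times b$ matrix $\Theta$ over $K_\infty$, let $\omega(\Theta)$ be the supremum of those $\omega$ for which $|\Theta Q-P|\le|Q|^{-\omega}$ has solutions $P\in F[T]^a$, $Q\in F[T]^b$ with $|Q|$ arbitrarily large.

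**Theorem 2 (rationality of exponents).** *For every algebraic irrational $\alpha\in K_\infty$, the exponent $\mu(\alpha)$ is rational. More generally, $\omega(\Theta)\in\mathbb Q\cup\{\infty\}$ for every matrix $\Theta$ with algebraic entries.*

With [S, T], this shows that the set of exponents of algebraic irrational series is exactly $\mathbb Q\cap[2,\infty)$.

**Theorem 3 (automatic continued fractions).** *Let $a_1,a_2,\ldots\in F[T]$ be nonconstant. Suppose that the sequence $(a_i)$ is either*

1. *$k$-automatic, where $k\geq2$ is not a power of $p$; or*
2. *a letter-to-letter image of a fixed point of a primitive morphism whose Perron eigenvalue is not a rational power of $p$.*

*Then $[0;a_1,a_2,\dots]$ is quadratic or transcendental over $K$.*

The condition on $k$ cannot be dropped, by [BH]. Theorems 2 and 3 hold for imperfect $F$ as well. Indeed, expanding in a basis of the perfect closure shows that degrees and exponents do not change under this extension.

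Write $\operatorname{Stiel}(\mathbf a)=a_0/(1+a_1x/(1+a_2x/(1+\cdots)))$.

**Theorem 4.** *Let $\mathbf a$ be a 2-automatic sequence of signs $\pm1$ that is not ultimately periodic.*

1. *The coefficients of $\operatorname{Stiel}(\mathbf a)$ are 2-automatic modulo $2^m$ for every $m$.*
2. *For every odd prime $p$, the reduction of $\operatorname{Stiel}(\mathbf a)$ modulo $p$ is transcendental over $\mathbb F_p(x)$.*

Part 1 contains the conjecture of [HH], and its proof is independent of the rest of the paper. All the other statements follow from the next theorem.

### 1.3. The Subspace Theorem

Let $L$ be a function field in one variable, with constant field $F$ and genus $g$. For a place $v$ put $|y|_v=\exp(-\deg v\cdot\operatorname{ord}_vy)$. For vectors, use the maximum norm and put $h(x)=\sum_v\log|x|_v$.

Fix $n\ge2$, a finite nonempty set $S$ of places, and matrices $A_v\in GL_n(L)$ for $v\in S$. The rows of $A_v$ are linear forms $\ell_{v,1},\dots,\ell_{v,n}$. Algebraic coefficients are handled by enlarging $L$, as in §4.

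A *weight* is a real family $c=(c_{v,i})_{v\in S,\,i\le n}$ with total sum $0$. Put $|c|=\max|c_{v,i}|$ and define the twisted height
$$h_c(x)=\sum_v\log\|x\|_v,\qquad 
\|x\|_v=\begin{cases}\max_i|\ell_{v,i}(x)|_v\,e^{-c_{v,i}}&v\in S,\\ |x|_v&v\notin S.\end{cases}$$
Let $\lambda_i(c)$ be the infimum of those $\lambda$ for which there are $i$ independent vectors with $h_c\le\lambda$. If $\lambda_m<\lambda_{m+1}$, the vectors with $h_c<\lambda_{m+1}$ span an $m$-dimensional space $V_m(c)$.

Fix an effective divisor $D$ of degree $\ge2g$ whose support contains $S$, such that all entries of all $A_v^{\pm1}$ lie in the Riemann–Roch space $\mathcal L(D)$. Define the space of *Frobenius sums*
$$\mathcal F_N(q)=\Big\{\sum_j a_jb_j^{\,q}:\ a_j,b_j\in\mathcal L(ND)\Big\}.$$
Its dimension is bounded independently of $q$, and $\mathcal F_N(q)\mathcal F_{N'}(q)\subset\mathcal F_{N+N'}(q)$.

**Theorem 5 (Subspace Theorem in characteristic $p$).** *For every $\varepsilon>0$ there is an effectively computable $N=N(n,\deg D,p,\varepsilon)$ with the following properties.*

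*(a) Let $x\in L^n\setminus\{0\}$ satisfy $h(x)\ge N$ and*
$$\sum_{v\in S}\sum_{i=1}^n\log\frac{|\ell_{v,i}(x)|_v}{|x|_v}\le-(n+\varepsilon)h(x).$$
*Then $x$ satisfies a nontrivial linear equation with coefficients in $\mathcal F_N(q)$, for some $q\in[h(x)/N,\,Nh(x)]$.*

*(b) Suppose $|c|\ge N$ and $\lambda_{m+1}(c)-\lambda_m(c)\ge\varepsilon|c|$. Then $V_m(c)$ has a basis with coordinates in $\mathcal F_N(q)$, for some $q\in[|c|/N,\,|c|]$.*

The idea is to do geometry of numbers over the subfield $L^q$, with $q$ a small multiple of $|c|$.

Several ingredients are borrowed. A space of multipliers almost stable under the coefficients is the device of Steinmetz [St], used by Wang [W] for her effective Subspace Theorem in characteristic zero. The twisted-height formulation follows [EF]. Frobenius families of exceptions occur for $S$-unit equations in Derksen–Masser [DM]. The linear forms in §5 are essentially those of [B].

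## 2. Frobenius sums

Extension of constants preserves orders and heights, and commutes with forming $\mathcal L(rD)$. So in this section we may take $F$ algebraically closed.

**Lemma 6.** *Let $q>r\deg D$. Every $F$-basis of $\mathcal L(rD)$ is linearly independent over $L^q$. A nonzero element of its $L^q$-span has, at every place, an order within $r\deg D$ of a multiple of $q$.*

*Proof.* Given $v$, choose a basis $(a_j)$ with distinct orders at $v$. These orders lie in an interval of length $r\deg D$ containing $0$, so they are distinct modulo $q$. The nonzero terms of a sum $\sum a_jy_j^q$ therefore have distinct orders. ∎

**Lemma 7.** *Fix $N$. Let $f\in\mathcal F_N(q)$ be nonzero, let $v\in S$, and let $x$ be a nonzero vector with coordinates in $\mathcal F_N(q)$. Then $\log|f|_v$ and $h(x)$ are $O(q)$, and*
$$\log|f|_v\in q\mathbb Z+O(1),\qquad h(x)\in q\mathbb Z+O(\sqrt q).$$
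*The constants do not depend on $q$, $f$ or $x$.*

*Proof.* The bounds $O(q)$ hold because $\mathcal F_N(q)\subset\mathcal L(N(q+1)D)$. Put $d=N\deg D$. We may assume $q>d$, and then Lemma 6 gives the assertion on $f$.

Let $X$ and $X'$ be the smooth projective curves over $F$ with function fields $L$ and $L^q$. Both have genus $g$. Let $\Gamma\subset X\times X'$ be the graph of the morphism $X\to X'$ of degree $q$ given by the inclusion. With $e_1=\mathrm{pt}\times X'$ and $e_2=X\times\mathrm{pt}$, we have
$$\Gamma\cdot e_1=1,\qquad\Gamma\cdot e_2=q,\qquad\Gamma^2=q(2-2g).$$

Discard the zero coordinates of $x$. Each remaining $x_i$ is the restriction to $\Gamma$ of a section of one and the same line bundle of bidegree $(d,d)$. Write the divisors of these sections as $Z+Z_i$, where $Z$ and the $Z_i$ are effective and no component is common to all $Z_i$. None of these divisors contains $\Gamma$, and
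$$h(x)=Z_1\cdot\Gamma-\sum_{P\in\Gamma}\min_i\,(Z_i\cdot\Gamma)_P.\tag{1}$$

Put $A=Z_1\cdot e_1$ and $B=Z_1\cdot e_2$. Both lie in $[0,d]$. The $Z_i$ span a linear system without fixed component, so $Z_1^2\ge0$ and they have at most $Z_1^2$ common points.

The classes $Z^\circ=Z_1-Be_1-Ae_2$ and $\Gamma^\circ=\Gamma-qe_1-e_2$ are orthogonal to $e_1$ and $e_2$. Their squares are $Z_1^2-2AB$ and $-2gq$. The Hodge index theorem gives $Z_1^2\le2d^2$ and
$$|Z_1\cdot\Gamma-qA-B|=|Z^\circ\cdot\Gamma^\circ|\le2d\sqrt{gq}.$$

It remains to treat the at most $2d^2$ nonzero terms of the sum in (1). At $P\in\Gamma$ choose local parameters $u$ on $X$ and $w$ on $X'$ such that $\Gamma$ is given by $w=u^q$. Write a local equation of $Z_i$ as $w^jG(u,w)$ with $G(u,0)\ne0$. Then $\operatorname{ord}_uG(u,0)\le Z_i\cdot e_2\le d<q$. Hence
$$(Z_i\cdot\Gamma)_P=jq+\operatorname{ord}_uG(u,0)\in q\mathbb Z+[0,d].\qquad∎$$

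## 3. Proof of the Subspace Theorem

The main step is that every twisted height has an almost reduced basis made of Frobenius sums.

**Proposition 8.** *For every $\eta>0$ there is an effective $N=N(n,\deg D,p,\eta)$ with the following property. If $t\ge N$ and $|c|\le t$, then there are $q\in[t/N,t]$ and a basis $x_1,\dots,x_n$ of $L^n$, with coordinates in $\mathcal F_N(q)$, such that $\sum_i h_c(x_i)\le\eta t$.*

*Proof.* Adding places to $S$ with $A_v=I$ and $c_{v,i}=0$ does not change $h_c$. So assume that $S$ is the support of $D$. Implied constants depend only on $n$ and $\deg D$. Take an integer $r\ge2$ and a power $q$ with $r\deg D<q\le t$. Both will be chosen in Step 4.

*Step 1: adapted bases.* Put $R=\dim\mathcal L(rD)\ge r/2$ and $U=\mathcal L(rD)^n$. By Riemann–Roch, $\dim\mathcal L((r-1)D)=R-\deg D$.

Fix $v\in S$. Let $b$ run through a basis of $\mathcal L((r-1)D)$, and let $\mathbf e_i$ be the standard basis vectors. The vectors $A_v^{-1}(b\mathbf e_i)$ lie in $U$ and satisfy $\log\|\cdot\|_v\le-c_{v,i}+2q$. Complete them to an $F$-basis $(u_{v,j})_{j\le nR}$ of $U$. The $n\deg D$ added vectors satisfy $\log\|\cdot\|_v\le t+2q$.

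Let $w_{v,j}$ be the bound just stated for $\log\|u_{v,j}\|_v$, and put $k_{v,j}=\lceil w_{v,j}/(q\deg v)\rceil$. Then $k_{v,j}=O(t/q)$. Each $c_{v,i}$ occurs exactly $R-\deg D$ times, and $\sum c_{v,i}=0$. Therefore
$$\frac qR\sum_{v,j}k_{v,j}\deg v\le O(t/r+q).\tag{2}$$

*Step 2: a filtration.* Fix $v_0\in S$, of degree $\delta$. For $y\in L^{nR}$ put
$$x(y)=\sum_jy_j^{\,q}\,u_{v_0,j}\in L^n.$$
By Lemma 6, this additive map is injective. Since $F$ is perfect, there are matrices $G_v\in GL_{nR}(F)$ with $x(y)=\sum_j(G_vy)_j^{\,q}\,u_{v,j}$.

For $m\in\mathbb Z$, let $\Lambda(m)$ be the $F$-space of those $y$ that are integral outside $S$ and satisfy
$$\operatorname{ord}_v(G_vy)_j\ge k_{v,j}-m\cdot\mathbf 1_{v=v_0}\qquad(v\in S,\ j\le nR).$$
For nonzero $y\in\Lambda(m)$ we have $\|x(y)\|_v\le1$ at every $v\ne v_0$, and $\log\|x(y)\|_{v_0}\le q\delta m$. Also $h_c(x)\ge h(x)-O(t)$ for every $x\neq0$. Hence
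$$-O(t)\le h_c(x(y))\le q\delta m.\tag{3}$$
In particular, $\Lambda(m)=0$ when $m$ is very negative.

Take large integers $N_v$. Inside $\mathcal L(mv_0+\sum_{v\in S} N_vv)^{nR}$, the space $\Lambda(m)$ is cut out by at most $\sum_{v,j}(N_v+k_{v,j})\deg v$ linear conditions. Riemann's inequality gives
$$\dim_F\Lambda(m)\ge nR(m\delta+1-g)-\sum_{v,j}k_{v,j}\deg v.\tag{4}$$

*Step 3: comparison of ranks.* Let $\rho(m)$ be the dimension of the $L$-span of $x(\Lambda(m))$ in $L^n$. Some projection onto $\rho(m)$ coordinates is injective on this span.

Let $Y$ be the $L$-span of $\Lambda(m)$ in $L^{nR}$. The projection embeds the $L^q$-space $x(Y)$ into the $L^q$-span of $\mathcal L(rD)^{\rho(m)}$. Thus $\dim_LY\le R\rho(m)$.

The vectors of $Y$ that satisfy the conditions of $\Lambda(m)$ at $v_0$ form a free $\mathcal O_{v_0}$-module of rank $\dim_LY$. The quotient $\Lambda(m)/\Lambda(m-1)$ embeds into the reduction of this module modulo $v_0$. Summing over $m$, we get
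$$\dim_F\Lambda(M)\le\delta R\sum_{m\le M}\rho(m).\tag{5}$$

*Step 4: conclusion.* Comparing (4) and (5) shows that $\rho(M)=n$ for large $M$. Let $m_i$ be the least $m$ with $\rho(m)\ge i$. For large $M$, the sum in (5) equals $\sum_i(M-m_i+1)$. So (2), (4) and (5) give
$$q\delta\sum_im_i\le qn(\delta+g-1)+\frac qR\sum_{v,j}k_{v,j}\deg v\le C\,(t/r+q),\tag{6}$$
where $C\ge1$ depends only on $n$ and $\deg D$.

Choose $y^{(i)}\in\Lambda(m_i)$ such that the vectors $x_i=x(y^{(i)})$ are independent over $L$. By (3) and (6), $\sum h_c(x_i)\le C(t/r+q)$.

By (3), each $m_i\ge-O(t/q)$. Then (6) gives $m_i=O(t/q)$. Hence the coordinates of the $y^{(i)}$ lie in $\mathcal L(sD)$ with $s=O(t/q)$, and those of the $x_i$ lie in $\mathcal F_{\max(r,s)}(q)$.

We may assume $\eta\le1$. Take $r=\lceil2C/\eta\rceil$, and let $q$ be the largest power of $p$ not exceeding $\eta t/(2C)$. For large $t$ we have $q>r\deg D$, and $s=O(p/\eta)$. ∎

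Extend $h_c$ to exterior powers using the matrices $\bigwedge^mA_v$, whose rows we write $\ell_{v,I}$, and the numbers $c_{v,I}=\sum_{i\in I}c_{v,i}$. For a subspace $V$, let $h_c(V)$ be the twisted height of a Plücker vector. The ultrametric inequality gives $h_c(\xi\wedge\xi')\le h_c(\xi)+h_c(\xi')$. The number $h_0=h_c(L^n)$ does not depend on $c$, and $|h_0|\le n\deg D$.

**Lemma 9.** *Let $x_1,\dots,x_n$ be a basis ordered by increasing $h_c$, and let $\Delta=\sum h_c(x_i)-h_0\ge0$ be its defect.*

1. *If $z\notin\langle x_1,\dots,x_{i-1}\rangle$, then $h_c(z)\ge h_c(x_i)-\Delta$. Hence $h_c(x_i)-\Delta\le\lambda_i\le h_c(x_i)$.*
2. *Every $m$-dimensional $V$ satisfies $h_c(V)\ge\lambda_1+\dots+\lambda_m-\Delta$.*
3. *If $\lambda_{m+1}-\lambda_m>\Delta$, then $V_m(c)=\langle x_1,\dots,x_m\rangle$ and $h_c(V_m(c))\le\lambda_1+\dots+\lambda_m+m\Delta$.*

*Proof.* For 1, exchange $z$ for a suitable $x_j$ with $j\ge i$. The heights of the new basis still sum to at least $h_0$. For 2, choose $n-m$ of the $x_j$ spanning a complement of $V$, and argue in the same way. For 3, part 1 gives $h_c(x_m)\le\lambda_m+\Delta<\lambda_{m+1}$. ∎

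*Proof of Theorem 5.* Part (b) follows from Lemma 9(3) and Proposition 8 with $t=|c|$ and $\eta=\varepsilon/2$.

For (a), we may assume that no $\ell_{v,i}(x)$ vanishes, since $\mathcal L(D)\subset\mathcal F_N(q)$. Put $a_{v,i}=\log(|\ell_{v,i}(x)|_v/|x|_v)$. The product formula gives $a_{v,i}=O(h(x))$. Define
$$c_{v,i}=a_{v,i}-\frac1n\sum_ja_{v,j}.$$
Then $|c|=O(h(x))$ and $h_c(x)\le-\varepsilon h(x)/n$.

Apply Proposition 8 with $t$ a constant multiple of $h(x)$. For large $h(x)$ it gives a basis of Frobenius sums with defect at most $\varepsilon h(x)/(2n)$. Since $h_c(x_n)\ge h_0/n$, Lemma 9(1) forces $x\in\langle x_1,\dots,x_{n-1}\rangle$. The minors of $(x_1,\dots,x_{n-1})$ give the required equation. ∎

## 4. Approximation of Laurent series

Let $A\in GL_n(K_\infty)$ have algebraic entries and rows $\ell_i$. For $c\in\mathbb R^n$ with sum $0$ and nonzero $z\in F[T]^n$, put
$$H_c(z)=\max_i(\log|\ell_i(z)|-c_i).$$
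Let $\lambda_i^K(c)$ be the successive minima of $H_c$. By Mahler's analogue of Minkowski's second theorem [M1], we have $\sum\lambda^K_i(c)=O(1)$, and $F[T]^n$ has a basis with $H_c(z_i)=\lambda^K_i(c)+O(1)$.

Let $L$ be a finite normal extension of $K$ containing the entries of $A$, inside an algebraic closure of $K_\infty$. Its constant field is perfect, so §§1.3–3 apply to it. Let $S$ be the set of places above $\infty$. The given absolute value defines a place $v_1\in S$, with $\log|y|_{v_1}=\kappa\log|y|$ for a positive integer $\kappa$.

For $v\in S$, choose $\sigma_v\in\operatorname{Aut}(L/K)$ with $|\sigma_vy|_v=|y|_{v_1}$, taking $\sigma_{v_1}=1$. Set $A_v=\sigma_v(A)$, $c_{v,i}=\kappa c_i$ and $\nu=\kappa|S|$. For primitive $z\in F[T]^n$,
$$h(z)=\nu\log|z|,\qquad h_c(z)=\nu H_c(z).$$
Mahler's basis thus has defect $O(1)$, and Lemma 9 gives $\lambda_i(c)=\nu\lambda_i^K(c)+O(1)$.

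**Lemma 10.** *Fix $\varepsilon>0$. Suppose that $|c|$ is large and $\lambda^K_{m+1}(c)-\lambda_m^K(c)\ge\varepsilon|c|$. Let $z_1,\dots,z_m\in F[T]^n$ be independent, with $H_c(z_i)\le\lambda_m^K(c)$. Then they span $V_m(c)$.*

*This space has a Plücker vector $\xi$ whose coordinates, and all $\ell_{v,I}(\xi)$, lie in $\mathcal F_N(q)$, with $N$ bounded and $q\asymp|c|$. Any two nonzero $m\times m$ minors $\pi,\pi'$ of the matrix $(\ell_i(z_j))$ satisfy*
$$\kappa\log|\pi/\pi'|\in q\mathbb Z+O(1).$$

*Proof.* We have $h_c(z_i)\le\nu\lambda^K_m(c)<\lambda_{m+1}(c)$, which gives the first claim. Let $\xi$ be the wedge product of the basis from Theorem 5(b). The minors are proportional to the numbers $\ell_{v_1,I}(\xi)$, so Lemma 7 gives the last claim. ∎

*Proof of Theorem 1.* Use the forms $X-\alpha Y$ and $Y$, and the point $x=(P,Q)$. The sum in Theorem 5(a) equals $\nu\log|\alpha-P/Q|+O(1)$, and $h(x)=\nu\deg Q+O(1)$. So for large $\deg Q$ we get $P/Q=f/f'$ with $f,f'\in\mathcal F_N(q)$ and $q\asymp\deg Q$. Solutions of positive degree are convergents, so only finitely many have small degree. Those with $Q$ constant are covered by enlarging $N$. This proves the first assertion, with $E=\mathcal L(ND)$.

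Now apply Lemma 7 to the vector $(f,f')$ and to the elements $f'$ and $\alpha f'-f$ of $\mathcal F_{N+1}(q)$. For $P/Q=P_i/Q_i$ it gives
$$\nu d_i\in q\mathbb Z+O(\sqrt q),\qquad\kappa(d_i+d_{i+1})\in q\mathbb Z+O(1).$$
Both quantities are $\asymp q$. This proves the second assertion. ∎

*Proof of Theorem 2.* If $\mu(\alpha)>2$, Theorem 1 shows that $\mu(\alpha)=1+\rho'/\rho$ for one of finitely many rational pairs.

For a matrix $\Theta$, use the $a$ forms $\Theta Q-P$, each with weight $-b$, and the $b$ coordinates of $Q$, each with weight $a$. Call this weight $c$, and put
$$\gamma=\liminf_{t\to\infty}\lambda_1^K(tc)/t\in[-a,0].$$
The inequality $H_{tc}(P,Q)\le\gamma't$ says that $\log|Q|\le(a+\gamma')t$ and $\log|\Theta Q-P|\le-(b-\gamma')t$. This gives the usual Dani correspondence $\omega(\Theta)=(b-\gamma)/(a+\gamma)$. So we must show that $\gamma\in\mathbb Q$, and we may assume $\gamma<0$.

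Choose $t_j\to\infty$ such that $\lambda^K_i(t_jc)/t_j\to\gamma_i$ for all $i$, with $\gamma_1=\gamma$. Since $\sum\gamma_i=0$, there is $m$ with $\gamma_1=\dots=\gamma_m<\gamma_{m+1}$. Let $W_j=V_m(t_jc)$, and take $\xi_j$ and $q_j$ from Lemma 10. For every $t>0$,
$$h_{tc}(W_j)=h(\xi_j)+\sum_{v\in S}\Big(\max_I\big(\log|\ell_{v,I}(\xi_j)|_v-t\,c_{v,I}\big)-\log|\xi_j|_v\Big).$$

By Lemma 7, every height and finite logarithm on the right is a bounded integer multiple of $q_j$, up to $o(q_j)$. Pass to a subsequence on which these integers, and the set of vanishing $\ell_{v,I}(\xi_j)$, are constant, and on which $t_j/q_j\to\tau_0\in(0,\infty)$. Then, uniformly for $\tau>0$,
$$h_{\tau q_jc}(W_j)/q_j\longrightarrow\phi(\tau),$$
where $\phi$ is continuous and consists of finitely many affine pieces with rational coefficients.

Apply Lemma 9 with Mahler's basis. Part 2 gives $\phi(\tau)\ge m\nu\gamma\tau$ for all $\tau>0$. Part 3 gives equality at $\tau_0$. Thus $m\nu\gamma$ is the minimum of $\phi(\tau)/\tau$ on $(0,\infty)$.

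On each piece, $\phi(\tau)/\tau=u+u'/\tau$ with $u,u'\in\mathbb Q$. So the minimum is attained at a break point, which is rational, or on a piece with $u'=0$. In both cases it is rational. ∎

## 5. Automatic continued fractions

Long repetitions in an algebraic continued fraction can occur only at special scales.

**Proposition 11.** *Let $\alpha=[0;a_1,a_2,\dots]$ be algebraic of degree $\ge3$, with $\deg a_i\le b$ for all $i$. Let $\varepsilon>0$. Suppose given indices $0\le i_j<i_j'$ and powers $q_j\to\infty$ of $p$ such that, with $s_j=d_{i_j}$ and $t_j=d_{i'_j}$:*

1. *$a_{i_j+l}=a_{i'_j+l}$ for $1\le l\le\varepsilon t_j$;*
2. *$i_j=0$ or $a_{i_j}\ne a_{i_j'}$;*
3. *$s_j/q_j\to\sigma$ and $t_j/q_j\to\tau\in(0,\infty)$.*

*Then $\sigma$ or $\tau$ is a nonzero rational number.*

*Proof.* We drop the index $j$ and pass to subsequences freely. Put $u=\varepsilon t$.

*Setup.* Let $\beta_i=[0;a_{i+1},a_{i+2},\dots]$ and $\gamma_i=Q_{i-1}/Q_i=[0;a_i,\dots,a_1]$, with $\gamma_0=0$. Define
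$$A=\begin{pmatrix}1&0\\-\alpha&1\end{pmatrix},\qquad M_i=\begin{pmatrix}Q_i&Q_{i-1}\\P_i&P_{i-1}\end{pmatrix},\qquad G_i=\begin{pmatrix}1&\gamma_i\\-\beta_i&1\end{pmatrix}.$$
Then $M_i\in GL_2(F[T])$, and multiplication by $G_i$ preserves the maximum norm. Moreover $AM_i=E_iG_i$, where the diagonal entries of $E_i=\operatorname{diag}(Q_i,\,P_{i-1}-\alpha Q_{i-1})$ have absolute values $e^{d_i}$ and $e^{-d_i}$.

Write $\beta,\gamma$ for the index $i$, and $\beta',\gamma'$ for $i'$. Hypothesis 1 gives $|\beta-\beta'|\le e^{-u}$. Hypothesis 2 gives $|\gamma-\gamma'|\ge e^{-2b}$. So the matrix
$$Z^0=G_{i'}G_i^{-1}=\frac1{1+\beta\gamma}\begin{pmatrix}1+\beta\gamma'&\gamma'-\gamma\\ \beta-\beta'&1+\beta'\gamma\end{pmatrix}$$
satisfies
$$|Z^0_{11}|=|Z^0_{22}|=1,\qquad e^{-2b}\le|Z^0_{12}|\le1,\qquad|Z^0_{21}|\le e^{-u}.\tag{7}$$

We apply §4 to $2\times2$ matrices $X$ over $F[T]$. The four linear forms $\ell_{11},\ell_{12},\ell_{21},\ell_{22}$ are the entries of $AXA^{-1}$. Write $X=M_{i'}YM_i^{-1}$, so that $Y$ also runs through all matrices over $F[T]$. Put $W=G_iYG_i^{-1}$ and $Z=Z^0W$. Then $AXA^{-1}=E_{i'}ZE_i^{-1}$, so
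$$|\ell_{11}|=e^{t-s}|Z_{11}|,\quad|\ell_{12}|=e^{t+s}|Z_{12}|,\quad|\ell_{21}|=e^{-t-s}|Z_{21}|,\quad|\ell_{22}|=e^{s-t}|Z_{22}|.\tag{8}$$

Let $f_Y(x)=Y_{21}+(Y_{22}-Y_{11})x-Y_{12}x^2$. This polynomial is zero exactly when $Y$ is scalar, and $|W_{21}|=|f_Y(\beta)|$. Take the weight
$$c=(t-s,\ t+s,\ -t-s-u,\ s-t)+\tfrac u4(1,1,1,1),$$
for which $|c|\asymp t$. By (7) and (8),
$$H_c(X)+\tfrac u4=\max\big(\log|Y|,\ u+\log|f_Y(\beta)|\big)=:J(Y).$$
Let $J_1\le\dots\le J_4$ be the successive minima of $J$. Then $J_1=J(I)=0$.

Whenever we use Lemma 10 below, its power of $p$ is comparable to $q_j$. Along a subsequence it is therefore a fixed rational multiple of $q_j$.

*Case 1: $J_2\gg t$.* Apply Lemma 10 with $m=1$ to $X^0=M_{i'}M_i^{-1}$. By (7) and (8), $\log|\ell_{12}(X^0)/\ell_{22}(X^0)|=2t+O(1)$. Hence $\tau\in\mathbb Q$.

*Case 2: $J_2=o(t)$.* Choose a nonscalar $Y$ with $J(Y)=J_2$. Call a sequence of polynomials $f\in F[T][x]$ *small* if their coefficients have size at most $e^{o(t)}$ and $|f(\beta)|\le e^{-\delta t}$ for a fixed $\delta>0$. Thus $f_Y$ is small. The partial quotients of $\beta$ have degree at most $b$, so nonzero polynomials of degree $\le1$ are never small, even along a subsequence. In particular $Y_{12}\ne0$. We need three facts.

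(i) *$J_3\gg t$.* Otherwise, along a subsequence, there is a small $f_{Y'}$ linearly independent of $f_Y$. Eliminating $x^2$ gives a nonzero small polynomial of degree $\le1$.

(ii) *The discriminant of $f_Y$ is nonzero for large $j$.* Suppose it vanishes. For odd $p$, the polynomial $-4Y_{12}f_Y$ is the square of a linear polynomial, which is then small. For $p=2$, we can write $f_Y=f_0^2+Tf_1^2$ with $f_0,f_1$ of degree $\le1$, because $F$ is perfect. The values $f_0(\beta)^2$ and $Tf_1(\beta)^2$ cannot cancel, as their degrees have different parity. So both $f_0$ and $f_1$ are small. Either way we have a contradiction.

(iii) *$\sigma>0$.* Otherwise $X'=M_iYM_i^{-1}$ is nonscalar of size $e^{o(t)}$, and
$$|f_{X'}(\alpha)|=e^{-2s}|W_{21}|\le e^{-u+o(t)}.$$
We have $f_{X'}(\alpha)\ne0$ since $\alpha$ has degree $\ge3$. This contradicts Liouville's inequality.

The discriminant of $f_Y$ lies in $F[T]$ and equals
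$$(\operatorname{tr}Y)^2-4\det Y=(W_{11}-W_{22})^2+4W_{12}W_{21}.$$
The last term tends to $0$, so (ii) gives $|W_{11}-W_{22}|\ge1$.

For matrix positions $k,l$ put $[k,l]=Z^0_kZ_l-Z^0_lZ_k$. All these brackets have size at most $e^{o(t)}$. From $Z=Z^0W$ and (7),
$$[11,22]=Z^0_{11}Z^0_{22}(W_{22}-W_{11})+O(e^{-u+o(t)}),$$
so $\log|[11,22]|=o(t)$. The identity
$$Z^0_{11}[12,22]-Z^0_{12}[11,22]+Z^0_{22}[11,12]=0$$
and (7) then show that, along a subsequence, $\log|[11,12]|=o(t)$ or $\log|[12,22]|=o(t)$.

By (i), Lemma 10 applies with $m=2$ to $X^0$ and $X$. By (8), three of the minors have absolute values
$$|[11,22]|,\qquad e^{2t}|[11,12]|,\qquad e^{2s}|[12,22]|.$$
So some ratio of nonzero minors has logarithm $2t+o(t)$ or $2s+o(t)$. Hence $\tau$ or $\sigma$ is rational. Both are nonzero, by (iii). ∎

*Proof of Theorem 3.* Suppose the continued fraction is algebraic of degree $\ge3$. We shall find indices satisfying hypotheses 1 and 2 of Proposition 11, and a number $\theta>1$ with $\log\theta/\log p\notin\mathbb Q$, such that
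$$s_j/\theta^j\to\sigma_0,\qquad t_j/\theta^j\to\tau_0>0.$$

This suffices. Choose $\zeta>0$ such that neither $\zeta\sigma_0$ nor $\zeta\tau_0$ is a nonzero rational. By Kronecker's theorem, along a subsequence there are powers $q_j$ of $p$ with $\theta^j/q_j\to\zeta$. This contradicts Proposition 11.

Write $a_{n+1}=\pi(w_n)$, where $w$ is a fixed point of a morphism $\varphi$.

*Primitive case.* The letter $w_0$ recurs, so $w$ begins with $Vw_0$ for a nonempty word $V$. Then $w$ begins with both $\varphi^j(w_0)$ and $\varphi^j(V)\varphi^j(w_0)$. Take $i_j=0$, let $i_j'$ be the length of $\varphi^j(V)$, and let $\theta$ be the Perron eigenvalue. The Perron–Frobenius theorem gives the required properties.

*Automatic case.* We can take $\varphi$ to be $k$-uniform [AS, Theorem 6.3.2]. Let $\psi=\varphi\times\varphi$ act on pairs of letters. After replacing $\varphi$ and $k$ by a power, we may assume that:

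- the powers of the stochastic matrix $k^{-1}\times(\text{incidence matrix of }\varphi)$ converge;
- for each pair $z$, the set of pairs occurring in $\psi^l(z)$ is the same for all $l\ge1$.

The first property shows that $d_{\lfloor yk^j\rfloor}/k^j$ converges for every $y\ge0$ in $\mathbb Z[1/k]$. Since $i\mapsto d_i$ is Lipschitz, $d_{i_j}/k^j$ converges whenever $i_j/k^j$ does.

Choose $n_0<n_1$ with $w_{n_0}=w_{n_1}$. Let $\Omega$ be the word of pairs $(w_n,w_{n+n_1-n_0})$, for $0\le n<n_0$. Call a pair a *mismatch* if its two letters have different images under $\pi$. Let $i_j$ be the length of the shortest prefix of $\psi^j(\Omega)$ containing all its mismatches, and put $i_j'=i_j+(n_1-n_0)k^j$. Then hypothesis 2 holds, and $a_{i_j+l}=a_{i_j'+l}$ for $1\le l\le k^j$.

Call a pair $z$ *bad* if $\psi(z)$ contains a mismatch. Let $r_j$ be the length of the shortest prefix of $\psi^j(\Omega)$ containing all its bad pairs. By the second property,
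$$(r_j-1)k^l\le i_{j+l}\le r_jk^l\qquad(l\ge1).$$
So $i_j/k^j$ is a Cauchy sequence, and we may take $\theta=k$. ∎

## 6. The continued fractions of Han and Hu

*Proof of Theorem 4(2).* Put $b_n=a_0a_1\cdots a_n\in\{\pm1\}$. Running products of an automatic sequence are automatic, by the theorem of Allouche and Mendès France quoted in [HH, Theorem 6.1]. So $(b_n)$ is 2-automatic. It is not ultimately periodic modulo $p$, because $a_n=b_{n-1}b_n$. Substituting $x=T^{-2}$ gives
$$T^{-1}\operatorname{Stiel}(\mathbf a)=[0;b_0T,b_1T,b_2T,\dots].$$
Quadratic series over a finite field have ultimately periodic continued fractions. So Theorem 3 shows that this series is transcendental. ∎

*Proof of Theorem 4(1).* We expand around the Catalan continued fraction. A first-order expansion of this kind appears in [HK].

Let $f_n$ be the tails defined by $f_n=1/(1+a_{n+1}xf_{n+1})$, so that $\operatorname{Stiel}(\mathbf a)=a_0f_0$. Substitute $x=z/(1+z)^2$ and put
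$$y_n=z^n(1+z)^{-n-1}f_0\cdots f_n\in z^n\mathbb Z[[z]],\qquad y_{-1}=1/z.$$
Then $(1+z)y_n=zy_{n-1}-a_{n+1}y_{n+1}$.

Let $\epsilon_l=-1-a_l$, which is even. Telescoping gives $y_n-zy_{n-1}=\sum_{l>n}\epsilon_ly_l$. So the coefficients $y(n,N)=[z^N]y_n$ satisfy
$$y(n,N)=\mathbf 1_{n=N}+\sum_{0\le i\le n}\ \sum_{i<l\le N}\epsilon_l\,y(l,N-n+i).\tag{9}$$

We show by induction on $m$ that $y(n,N)\bmod2^m$ is a 2-automatic function of $(n,N)$. This is clear for $m=1$. Suppose it holds for $m$. Addition and comparison are recognized by finite automata, and $\epsilon_l$ is even. So the summand in (9), taken modulo $2^{m+1}$ and extended by zero, is computed by an automaton reading $(n,N,i,l)$.

We have $i,l\le\max(n,N)$. The sum is therefore computed by an automaton that reads $(n,N)$ and records, modulo $2^{m+1}$, how many choices of digits for $(i,l)$ lead to each state. This completes the induction. In particular, $y_0(z)\bmod2^m$ is 2-automatic.

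It remains to return to the variable $x$. We use the constant-term method of Rowland and Zeilberger [RZ]. With $P=(1+z)^2/z$, the change of variable in a residue gives
$$[x^n]f_0=\operatorname{CT}\big((1-z)\,y_0\,P^n\big).$$
Work modulo $2^m$, and put $W=P^{2^{m-1}}$. Then $W(z)^2=W(z^2)$. Let $\Lambda_0$ be the operator $\sum g_nz^n\mapsto\sum g_{2n}z^n$. For every Laurent series $H$ and $e\in\{0,1\}$,
$$\operatorname{CT}(HW^{2n+e})=\operatorname{CT}\big(\Lambda_0(HW^e)\,W^n\big).$$

Let $\mathcal M$ be the module spanned by the series $z^jG$, where $|j|\le2^m$ and $G$ lies in the 2-kernel of $y_0$. It is finite, and it is stable under both maps $H\mapsto\Lambda_0(HW^e)$. Hence $n\mapsto\operatorname{CT}(HW^n)$ is 2-automatic for every $H\in\mathcal M$.

Finally, $(1-z)y_0P^r\in\mathcal M$ for $0\le r<2^{m-1}$. So $[x^n]f_0\bmod 2^m$ is 2-automatic on each residue class modulo $2^{m-1}$, and therefore 2-automatic. ∎
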